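\documentclass[10pt,reqno]{amsart}
\usepackage[margin=22mm]{geometry}
\usepackage{amssymb,amsmath,amsthm,mathrsfs}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Lat}{\mathbb L}
\newcommand{\Pp}{\mathbb P}
\newcommand{\Ee}{\mathbb E}
\newcommand{\sE}{\mathcal E}
\newcommand{\sD}{\mathcal D}
\newcommand{\sH}{\mathcal H}
\newcommand{\sB}{\mathscr B}
\newcommand{\Cv}{\mathsf C}
\newcommand{\e}{\varepsilon}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{assumption}[theorem]{Assumption}
\numberwithin{equation}{section}

\begin{document}
\allowdisplaybreaks

\title[Long-range discrete Gaussian chains at all temperatures]
{Scaling limits and sharp homogenization errors for long-range discrete Gaussian chains at all temperatures}
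\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In this paper, we identify the scaling limit of the integer-valued Gaussian chain associated with a symmetric L\'evy-type form on $\Z$ with periodic coefficients, at every temperature. Our main estimate says that the integer constraint changes the inverse covariance by a form comparable to the nearest-neighbour Dirichlet form. In the stable and critical regimes the limit is therefore that of the real-valued chain, which proves Garban's conjecture on the invisibility of the integers. In the diffusive regime the limit is a Brownian bridge with strictly smaller variance. In all three regimes we find the exact order of the error. The same method shows that the planar model with interaction $|x-y|^{-4}$ is localized at every temperature, which answers a second question of Garban.
\end{abstract}

\maketitle

\section{Introduction}\label{section1}

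\subsection{Setting and background}
We consider the non-local Dirichlet form
\begin{equation}\label{form}
\sE(u)=\beta\sum_{x\in\Z}\sum_{n\ge1}\big(u(x+n)-u(x)\big)^2K(x,x+n)j(n),\qquad u:\Z\to\R.
\end{equation}
Here $\beta>0$ is the inverse temperature, $K:\Z\times\Z\to(0,\infty)$ is symmetric and $p$-periodic in each variable, and the jumping kernel $j\ge0$ satisfies
\begin{equation}\label{moment}
j(1)>0\quad\hbox{and}\quad\sum_{n\ge1}n^{1+\delta}j(n)<\infty\ \hbox{ for some }\delta\in(0,1).
\end{equation}
Write $\nabla u(x)=u(x+1)-u(x)$, and set
$$
\sD(u)=\sum_{x\in\Z}|\nabla u(x)|^2,\qquad \bar K=\frac1{p^2}\sum_{x,y=1}^pK(x,y),\qquad m(r)=\sum_{1\le n\le r}n^2j(n).
$$
Note that $\sE\ge a\sD$, where $a:=\beta j(1)\min K>0$.

For an interval $I$ with integer endpoints and length $|I|\ge2$, let $V_I$ be the space of functions $u:\Z\to\R$ that vanish outside the interior of $I$. The \emph{discrete Gaussian chain} in $I$ is the random integer-valued function $\psi\in V_I$ with law
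$$
\Pp_I(\psi)\propto e^{-\sE(\psi)/2}.
$$
For a positive definite quadratic form $Q$ on a finite-dimensional space, the dual form is $Q^*(f)=\sup_u\{2f(u)-Q(u)\}$. Its matrix is the inverse of that of $Q$. For a linear functional $f$ on $V_I$, put
$$
\Cv_I(f)=\Ee_I[f(\psi)^2],\qquad \Gamma_I(f)=(\sE|_{V_I})^*(f).
$$
Thus $\Cv_I$ is the covariance of the chain, and $\Gamma_I$ is the covariance of the real-valued Gaussian chain with the same energy. The integers are called \emph{invisible} if the two chains have the same scaling limit, including the constant in front.

\begin{assumption}\label{ass}\it
One of the following conditions is satisfied.
\begin{itemize}
\item[\rm(i)] {\rm(Subcritical $\alpha$-stable regime)} $j$ is regularly varying with index $-1-\alpha$ for some $\alpha\in(1,2)$.
\item[\rm(ii)] {\rm(Critical regime)} $j$ is regularly varying with index $-3$, and $m(\infty)=\infty$.
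\item[\rm(iii)] {\rm(Supercritical diffusive regime)} $m(\infty)<\infty$.
\end{itemize}
In cases {\rm(i)} and {\rm(ii)}, if $K$ is not constant, we also require
\begin{equation}\label{bv}
\sum_{n\ge1}n^2|j(n+1)-j(n)|<\infty.
\end{equation}
\end{assumption}

We set $\alpha=2$ in cases (ii) and (iii), so that $m$ is always regularly varying with index $2-\alpha$. By \eqref{moment} and summation by parts, \eqref{bv} holds whenever $j$ is eventually monotone.

Let us recall what is known for $K\equiv1$ and $j(n)\asymp n^{-s}$. For $s=2$ the chain has a roughening transition, by Kjaer and Hilhorst \cite{KH} and Fr\"ohlich and Zegarlinski \cite{FZ}. This borderline case is excluded by \eqref{moment}. For $s>2$, Coquille, van Enter, Le Ny and Ruszel \cite{CELR} proved delocalization in a qualitative sense. Garban \cite[Theorem 1.1]{G} proved invisibility for $s\in[2,3)$, provided that $\beta$ is small and $j$ is a particular kernel admitting a local two-dimensional extension. He conjectured invisibility for all $\beta$ when $s\in(2,3)$ \cite[Open Problem 3]{G}, and expected the choice of kernel to be immaterial. He left the case $s=3$ without a conjecture. For $s>3$ he showed that the integers are visible when $\beta$ is large, and predicted this for all $\beta$.

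Subsequently, Coquille, Dario and Le Ny \cite{CDL} obtained the order of the variance for all $\beta$ and $s\in(2,3]$. For large $\beta$ the constants in their lower and upper bounds are of order $e^{-C\beta}$ and $1/\beta$, and they record invisibility in this range as open. A disordered version of the chain is studied by Chalhoub, Dario, Faipeur and Le Ny \cite{CDFL}.

Our setting comes from periodic homogenization. Chen, Chen, Kumagai and Wang \cite{CCKW} derived high-order rates for the continuum analogue of \eqref{form}, in three regimes corresponding to those above, by estimating separately the small, intermediate and large jumps. We also treat a different periodic structure, namely the constraint $\psi(x)\in\Z$, and we answer all the questions just listed.

\subsection{Three typical examples}
We measure the effect of the integers by
\begin{equation}\label{defXi}
\Xi(x,r)=\lim_{N\to\infty}\big(\Gamma_{[-N,N]}-\Cv_{[-N,N]}\big)(f_{x,r}),\qquad f_{x,r}(u)=u(x+r)-u(x).
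\end{equation}
In the first two examples $\beta>0$ and $K$ are arbitrary, $\psi$ has law $\Pp_{[0,N]}$ and is interpolated linearly, and convergence is in law in $C[0,1]$. The estimates for $\Xi$ hold for $x\in\Z$ and $r\ge3$. We write $\mathsf b$ for the standard Brownian bridge.

\begin{example}\label{ex1}\it
Let $j(n)=n^{-s}$.
\begin{itemize}
\item[\rm(1)] If $s\in(2,3)$, then $N^{1-s/2}\psi(N\cdot)$ converges to the fractional Gaussian field which vanishes outside $(0,1)$ and has Cameron--Martin form $\beta\bar K\iint_{t<t'}(g(t)-g(t'))^2|t-t'|^{-s}\,dt\,dt'$. Moreover,
$$
\Xi(x,r)\asymp\begin{cases}1,&2<s<5/2,\\ \log r,&s=5/2,\\ r^{2s-5},&5/2<s<3.\end{cases}
$$
\item[\rm(2)] If $s=3$, then $(\log N/N)^{1/2}\psi(N\cdot)$ converges to $(\beta\bar K)^{-1/2}\mathsf b$, and $\Xi(x,r)\asymp r/(\log r)^2$.
\item[\rm(3)] If $s>3$, then $N^{-1/2}\psi(N\cdot)$ converges to $\sigma\mathsf b$ for some $\sigma>0$. The integers are visible, and $\Xi(x,r)\asymp r$.
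\end{itemize}
\end{example}

A logarithmic factor locates the threshold of visibility more precisely.

\begin{example}\label{ex2}\it
Let $j(n)=n^{-3}(\log(n+2))^\gamma$. The integers are invisible if and only if $\gamma\ge-1$. The error $\Xi(x,r)$ is of order $r(\log r)^{-2\gamma-2}$ for $\gamma>-1$, of order $r(\log\log r)^{-2}$ for $\gamma=-1$, and of order $r$ for $\gamma<-1$.
\end{example}

The last example concerns the critical kernel in dimension two. Garban \cite[Proposition 1.5]{G} bounded the variance in a box of side $N$ by $O(\log\log N)$, and asked whether this model has a localization--delocalization transition. It does not.

\begin{example}\label{ex3}\it
The integer-valued Gaussian field on $\Z^2$ with couplings $|x-y|^{-4}$ and zero exterior condition has bounded variance, uniformly in the domain, at every temperature.
\end{example}

\subsection{Remarks and novel contributions}
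\begin{itemize}
\item[(i)] Lemma \ref{dyadic} resembles the splitting in \cite{CCKW}: at a given scale the shorter jumps are controlled by the gradient of a function and the longer ones by its size. We take one device from \cite{CCKW}: the coefficient $K$ is averaged in the jump variable and then in the position variable. Lemma \ref{average} is a version of this for quadratic forms. It shows that the periodic coefficient costs only a multiple of $\sD$, whose size relative to $\sE$ at scale $N$ is $1/m(N)$. This ratio corresponds to the parameter $\e^2\varphi(\e)$ of \cite{CCKW}. Theorem \ref{thm1} shows the same for the integer constraint.

\item[(ii)] The constraint has no linear cell problem. We split the kernel at every dyadic scale, compare with a hierarchical model, and analyse its dual by a two-step recursion (Proposition \ref{hier}). The comparison loses large factors in the energy. They do not affect the limit, because we compare the differences $\Cv^*-\sE$ instead of the covariances. This is why no condition on $\beta$ is needed.

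\item[(iii)] The correlation inequalities are due to Regev and Stephens-Davidowitz \cite{RS}; related ones go back to Fr\"ohlich and Park \cite{FP}. They were applied to height functions in \cite{AHPS,G,CDL}. Hierarchical comparison originates with Dyson \cite{D}, and duality for the chain with \cite{KH}. A hierarchical discrete Gaussian model in its rough phase is studied in \cite{BH}. Proposition \ref{hier} is a statement of mass generation at all temperatures, in the spirit of G\"opfert and Mack \cite{GM}. In the diffusive regime we use that a cut has bounded energy, an idea familiar from \cite{BLP}.
\end{itemize}

Section \ref{section2} states the main results. Section \ref{section3} contains the correlation inequalities, the decomposition of the kernel and the hierarchical estimate. The theorems and examples are proved in Section \ref{section4}. The appendix derives the correlation inequalities from \cite{RS}. Constants $c,C>0$ may change from line to line. They may depend on $\beta$, $K$ and $j$, but never on the domain.

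\section{Main Results}\label{section2}

\subsection{Estimates common to all regimes}
The first theorem needs only \eqref{moment}.

\begin{theorem}\label{thm1}
For every $\beta>0$ there are constants $c_0,C_0>0$ such that, for every interval $I$,
\begin{equation}\label{main}
\sE+c_0\sD\le\Cv_I^*\le\sE+C_0\sD\quad\hbox{on }V_I.
\end{equation}
Moreover, for every linear functional $f$ on $V_I$, with dual forms taken on $V_I$,
\begin{equation}\label{laplace}
\tfrac12(\sE+C_0\sD)^*(f)\le\log\Ee_Ie^{f(\psi)}\le\tfrac12\sE^*(f).
\end{equation}
\end{theorem}

\begin{theorem}\label{thm2}
Suppose that Assumption {\rm\ref{ass}} holds. For every $\beta>0$ the limit \eqref{defXi} exists, and
$$
\Xi(x,r)\asymp\sum_{n=1}^r\frac1{m(n)^2},\qquad x\in\Z,\ r\ge1.
$$
\end{theorem}

\subsection{Subcritical $\alpha$-stable regime}
For $u\in V_{[0,N]}$, interpolated linearly, define
$$
T_Nu(t)=\big(m(N)/N\big)^{1/2}u(Nt).
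$$
Let $c_2=1$, and $c_\alpha=2(2-\alpha)\int_0^\infty(1-\cos z)z^{-1-\alpha}\,dz$ for $\alpha<2$. With $\hat g(\xi)=\int g(t)e^{-i\xi t}\,dt$, set
$$
\bar\sE(g)=\frac{\beta\bar Kc_\alpha}{2\pi}\int_\R|\xi|^\alpha|\hat g(\xi)|^2\,d\xi.
$$
Let $\bar X$ be the centred Gaussian process on $[0,1]$ whose covariance is the Green function of $\bar\sE$ in $(0,1)$. That is, for every finite linear combination $\mu$ of point masses,
\begin{equation}\label{green}
\Ee[\mu(\bar X)^2]=\sup_{g\in C_c^\infty(0,1)}\{2\mu(g)-\bar\sE(g)\}.
\end{equation}

\begin{theorem}\label{thm3}
Suppose that Assumption {\rm\ref{ass}(i)} holds, and let $\beta>0$. Under $\Pp_{[0,N]}$, the process $T_N\psi$ converges to $\bar X$ in law in $C[0,1]$. The real-valued chain has the same limit.
\end{theorem}

\subsection{Critical regime}

\begin{theorem}\label{thm4}
Suppose that Assumption {\rm\ref{ass}(ii)} holds, and let $\beta>0$. Under $\Pp_{[0,N]}$, the process $T_N\psi$ converges to $(\beta\bar K)^{-1/2}\mathsf b$ in law in $C[0,1]$. The real-valued chain has the same limit.
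\end{theorem}

In the plane, the critical kernel leads to the opposite behaviour.

\begin{theorem}\label{thm5}
Let $J:\Z^2\times\Z^2\to[0,\infty)$ be symmetric, with $\sum_yJ(x,y)<\infty$ for all $x$ and $J(x,y)\ge c|x-y|^{-4}$ for $x\ne y$. For finite $U\subset\Z^2$, let $\psi:\Z^2\to\Z$ vanish outside $U$ and have law proportional to $\exp(-\frac\beta2\sum_{\{x,y\}}J(x,y)(\psi(x)-\psi(y))^2)$. Then, for every $\beta>0$,
$$
\sup_U\sup_{x\in U}\Ee[\psi(x)^2]<\infty.
$$
\end{theorem}

\subsection{Supercritical diffusive regime}

\begin{theorem}\label{thm6}
Suppose that Assumption {\rm\ref{ass}(iii)} holds, and let $\beta>0$. There is $\sigma>0$ such that, under $\Pp_{[0,N]}$, the process $N^{-1/2}\psi(N\cdot)$ converges to $\sigma\mathsf b$ in law in $C[0,1]$. The integers are visible: there is $c\in(0,1)$ such that $\Cv_I\le(1-c)\Gamma_I$ for all $I$.
\end{theorem}

\section{Preliminaries}\label{section3}

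\subsection{Gaussian measures on lattices}
Let $\Lat$ be a discrete subgroup of a finite-dimensional real vector space $E$. Let $Q\ge0$ be a quadratic form on $E$ which is positive definite on the span of $\Lat$. Give $x\in\Lat$ a probability proportional to $e^{-Q(x)/2}$. For $y\in E$ and a linear functional $f$, define
$$
\theta_Q(y)=\frac{\sum_{x\in\Lat}e^{-Q(x+y)/2}}{\sum_{x\in\Lat}e^{-Q(x)/2}},\qquad
\Cv_Q(f)=\Ee[f(x)^2],\qquad \Lambda_Q(f)=\log\Ee e^{f(x)}.
$$
The following consequences of \cite{RS} are proved in the appendix.

\begin{lemma}\label{rs}
In {\rm(2)--(4)} the lattices are assumed to span their ambient spaces.
\begin{itemize}
\item[\rm(1)] The function $\theta_Q$ is positive definite, takes values in $(0,1]$, and is non-increasing in $Q$. It satisfies $\theta_Q(2y)\ge\theta_Q(y)^4$.
\item[\rm(2)] Both $\Lambda_Q$ and $\Cv_Q$ are non-increasing in $Q$. Furthermore,
$$
\tfrac12\Cv_Q\le\Lambda_Q\le\tfrac12Q^*,\qquad
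\Lambda_Q(f+g)+\Lambda_Q(f-g)\ge2\Lambda_Q(f)+2\Lambda_Q(g).
$$
\item[\rm(3)] The form $\Cv_Q^*-Q$ is non-decreasing in $Q$.
\item[\rm(4)] Let $(E',\Lat',Q')$ be another such triple. If $P:E\to E'$ is linear, $P\Lat\subset\Lat'$ and $Q\ge Q'\circ P$, then $\Cv_Q(f\circ P)\le\Cv_{Q'}(f)$ for every $f$.
\end{itemize}
\end{lemma}

We also need a duality identity. Suppose that $\Lat$ has full rank, that $Q(x)=\sum_i\eta_ix_i^2$ in some linear coordinates, and that $z_i$ are the dual coordinates. Poisson summation gives
$$
\sum_{x\in\Lat}e^{-Q(x)/2}=c_\Lat\prod_i\eta_i^{-1/2}\sum_{z\in\Lat^*}\exp\Big(-2\pi^2\sum_iz_i^2/\eta_i\Big).
$$
Let $\Ee^*$ refer to the weights on the dual lattice $\Lat^*$ in the last sum. Taking the logarithmic derivative in $\eta_i$, we get
\begin{equation}\label{dual}
\eta_i\,\Ee[x_i^2]=1-\frac{4\pi^2}{\eta_i}\,\Ee^*[z_i^2].
\end{equation}

\subsection{Decomposition of the jumping kernel}
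We write $\|\cdot\|$ for the $\ell^2$ norm and $\nabla_nu(x)=u(x+n)-u(x)$. Then
\begin{equation}\label{jump}
\|\nabla_nu\|^2\le\min\{n^2\sD(u),\,4\|u\|^2\}.
\end{equation}
Given $M\ge1$ and $1\le k\le M$, let $\sB_k$ be the partition of $\{0,\dots,2^M-1\}$ into consecutive blocks of length $2^k$. For $B\in\sB_k$ with left and right halves $B^+$ and $B^-$, put
$$
\Delta_B(q)=\sum_{x\in B^+}q(x)-\sum_{x\in B^-}q(x).
$$
When $\sum_xq(x)=0$, the Haar expansion reads
\begin{equation}\label{haar}
q=\sum_{k=1}^M\sum_{B\in\sB_k}2^{-k}\Delta_B(q)(\mathbf 1_{B^+}-\mathbf 1_{B^-}),\qquad
\|q\|^2=\sum_{k=1}^M\sum_{B\in\sB_k}2^{-k}\Delta_B(q)^2.
\end{equation}

To treat an arbitrary length $N$, choose $M$ with $2^{M-1}<N\le2^M$. Fix a map $\iota:\{0,\dots,N\}\to\{0,\dots,2^M\}$ with $\iota(0)=0$, $\iota(N)=2^M$ and increments in $\{1,2\}$. Let $S$ be the set of sites omitted by $\iota$. For $u\in V_{[0,2^M]}$ we regard $u\circ\iota$ as an element of $V_{[0,N]}$, and define
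$$
\sE'(u)=\sE(u\circ\iota)+\sum_{y\in S}(u(y)-u(y-1))^2.
$$

\begin{lemma}\label{dyadic}
There is $A_0>0$, independent of $N$, such that with $\eta_k=A_02^{-\delta k/2}$,
$$
\sE'(u)\le\sH(u):=\sum_{k=1}^M\eta_k\sum_{B\in\sB_k}\Delta_B(\nabla u)^2,\qquad u\in V_{[0,2^M]}.
$$
\end{lemma}
\begin{proof}
Write $u=\sum_ku_k$, where $u_k\in V_{[0,2^M]}$ and $\nabla u_k$ is the level $k$ part of \eqref{haar} for $q=\nabla u$. Let $h_k=\sum_{B\in\sB_k}\Delta_B(\nabla u)^2$. On each $B\in\sB_k$ the function $u_k$ is a tent of height $|\Delta_B(\nabla u)|/2$. Hence
$$
\sD(u_k\circ\iota)\le2\sD(u_k)=2^{1-k}h_k,\qquad \|u_k\circ\iota\|^2\le2^{k-2}h_k.
$$
Use the first bound in \eqref{jump} for $n\le2^k$ and the second for $n>2^k$. By \eqref{moment},
$$
\sE(u_k\circ\iota)\le C\Big(2^{-k}\sum_{n\le2^k}n^2j(n)+2^k\sum_{n>2^k}j(n)\Big)h_k\le C2^{-\delta k}h_k.
$$
The triangle inequality for $\sE^{1/2}$ and the Cauchy--Schwarz inequality give
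$$
\sE(u\circ\iota)\le\Big(\sum_k2^{-\delta k/2}\Big)\sum_k2^{\delta k/2}\sE(u_k\circ\iota)\le C\sum_k2^{-\delta k/2}h_k.
$$
Finally, the sum over $S$ is at most $\sD(u)=\sum_k2^{-k}h_k$.
\end{proof}

Next we remove the periodic coefficient, at the price of a multiple of $\sD$.

\begin{lemma}\label{average}
Under Assumption {\rm\ref{ass}} there is an integer $A\ge1$ such that the form
$$
\sE_0(u)=\frac a2\sD(u)+\beta\bar K\sum_{n>A}j(n)\|\nabla_nu\|^2
$$
satisfies $\sE_0\le\sE\le\sE_0+C\sD$ on finitely supported functions.
\end{lemma}
\begin{proof}
The jumps with $n\le A$ contribute between $a\sD$ and $C_A\sD$ to $\sE$. Put
$$
F(x,n)=\mathbf 1_{\{n>A\}}j(n)|\nabla_nu(x)|^2,\qquad R=\sum_{x,n}(K(x,x+n)-\bar K)F(x,n).
$$
It suffices to show that $|R|\le\e_A\sD(u)$, where $\e_A\to0$ as $A\to\infty$. This is trivial if $K$ is constant, and follows from \eqref{jump} in case (iii). So assume \eqref{bv}.

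Let $\bar K(x)=p^{-1}\sum_{n=1}^pK(x,x+n)$. A periodic sequence with mean zero has a bounded primitive. Thus there are bounded functions $\chi_1,\chi_2$ with
$$
K(x,x+n)-\bar K(x)=\chi_1(x,n)-\chi_1(x,n-1),\qquad \bar K(x)-\bar K=\chi_2(x)-\chi_2(x-1).
$$
Summing by parts in $n$ and in $x$ respectively, we obtain
$$
|R|\le C\sum_{x,n}\big(|F(x,n+1)-F(x,n)|+|F(x+1,n)-F(x,n)|\big).
$$
We have $\|\nabla_{n+1}u-\nabla_nu\|^2=\sD(u)$ and $\|\nabla_nu(\cdot+1)-\nabla_nu\|^2\le4\sD(u)$. So \eqref{jump} and the Cauchy--Schwarz inequality yield
$$
|R|\le C\Big(A^2j(A+1)+\sum_{n>A}\big(nj(n)+n^2|j(n+1)-j(n)|\big)\Big)\sD(u).
$$
Since $A^2j(A+1)\le\sum_{n>A}n^2|j(n+1)-j(n)|$, the factor in front of $\sD(u)$ tends to zero.
\end{proof}

With $\hat u(\omega)=\sum_xu(x)e^{-i\omega x}$, we have $\sE_0(u)=\frac1{2\pi}\int_{-\pi}^\pi\lambda|\hat u|^2\,d\omega$, where
$$
\lambda(\omega)=a(1-\cos\omega)+2\beta\bar K\sum_{n>A}j(n)(1-\cos n\omega).
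$$

\begin{lemma}\label{symbol}
Suppose that Assumption {\rm\ref{ass}} holds.
\begin{itemize}
\item[\rm(1)] $\lambda(\omega)\asymp\omega^2m(\pi/|\omega|)$ for $0<|\omega|\le\pi$.
\item[\rm(2)] For finitely supported $u$, we have $|\nabla_ru(x)|^2\le C\sE_0(u)\,r/m(r)$. For $u\in V_{[0,N]}$,
\begin{equation}\label{holder}
|T_Nu(t)-T_Nu(t')|^2\le C|t-t'|^{(\alpha-1)/2}\sE_0(u),\qquad t,t'\in[0,1].
\end{equation}
\item[\rm(3)] In cases {\rm(i)} and {\rm(ii)}, the function $\lambda_N(\xi):=N^2\lambda(\xi/N)/m(N)$ converges pointwise to $\beta\bar Kc_\alpha|\xi|^\alpha$, and $\lambda_N(\xi)\le C(1+\xi^2)$.
\end{itemize}
\end{lemma}
\begin{proof}
We use Karamata's theorem and Potter's bounds; see \cite[Section 1.5]{BGT}. In case (i), $r^3j(r)/m(r)\to2-\alpha$. In every case
\begin{equation}\label{tail}
r^2\sum_{n>r}j(n)\le Cm(r),
\end{equation}
and in case (ii) the left side is $o(m(r))$.

(1) For $n\le\pi/|\omega|$ we have $1-\cos n\omega\asymp n^2\omega^2$. The missing terms $n\le A$ are comparable to $a(1-\cos\omega)$, and the terms $n>\pi/|\omega|$ are bounded by \eqref{tail}.

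(2) By the Cauchy--Schwarz inequality and (1), $|\nabla_ru(x)|^2$ is at most $\sE_0(u)$ times
$$
C\int_0^\pi\frac{1\wedge r^2\omega^2}{\omega^2m(\pi/\omega)}\,d\omega
\le C\int_1^\infty\frac{1\wedge(r/z)^2}{m(z)}\,dz\le\frac{Cr}{m(r)}.
$$
The last step uses $2-\alpha<1$. As $r/m(r)$ has index $\alpha-1$, Potter's bounds give \eqref{holder} on $N^{-1}\Z$. It extends to $[0,1]$ by linear interpolation.

(3) Splitting the sum at $n=N$ and using \eqref{tail} gives the upper bound. The first term of $\lambda$ and the missing jumps $n\le A$ affect $\lambda_N$ by $O(\xi^2/m(N))$, which tends to zero. Fix $\xi$ and a small $\e>0$.

In case (i), the jumps $n\le\e N$ and $n\ge N/\e$ contribute $O(\e^{2-\alpha})$ and $O(\e^\alpha)$ in the limit. The intermediate jumps form a Riemann sum converging to
$$
2\beta\bar K(2-\alpha)\int_\e^{1/\e}(1-\cos\xi z)z^{-1-\alpha}\,dz.
$$
In case (ii), the jumps $n\le\e N$ contribute $\beta\bar K\xi^2+O(\e^2)+o(1)$, and the others contribute $o(1)$. Let $\e\to0$ in both cases.
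\end{proof}

\subsection{A hierarchical model}
For $B\in\sB_k$ put $d_B=2^{-k}\Delta_B$. Then $2d_B(z)$ is the difference between the averages of $z$ over $B^+$ and $B^-$. Given positive numbers $(b_k)_{k\ge1}$, let $\nu_M$ be the probability measure on $\Z^{2^M}/\Z\mathbf 1$ defined by
\begin{equation}\label{nu}
\nu_M(z)\propto\exp\Big(-\sum_{k=1}^Mb_k\sum_{B\in\sB_k}(2d_B(z))^2\Big).
\end{equation}

\begin{proposition}\label{hier}
The following bounds hold for all $M\ge k\ge1$ and $B\in\sB_k$, with constants depending only on the sequence $(b_k)$.
\begin{itemize}
\item[\rm(1)] If $\inf_kb_k/k>0$, then $\nu_M(d_B^2)\le Ce^{-ck}$.
\item[\rm(2)] If $\inf_k2^{-\gamma k}b_k>0$ for some $\gamma>0$, then $\nu_M(d_B^2)\le C2^{-k}$.
\end{itemize}
\end{proposition}
\begin{proof}
Let $v_k$ be the value of $\nu_k(d_B^2)$ for the single block of length $2^k$. Lemma \ref{rs}(4), applied to the restriction to $B$, gives $\nu_M(d_B^2)\le v_k$. So it is enough to bound $v_k$ for large $k$.

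Under $\nu_k$, the average $\bar z$ of $z$ is defined modulo $1$ and has a symmetric law. Set
$$
W_k(h)=\nu_k(\cos2\pi h\bar z)\quad(h\in\Z),\qquad w_k=W_k(1),\qquad \rho_k=1-w_k,
$$
with $W_0\equiv1$. The measure $\nu_k$ has the following description. Take two independent samples of $\nu_{k-1}$, represented so that their averages $s,s'$ lie in $[-\frac12,\frac12)$. Add an integer $l$ to the first sample, and weight the result by $e^{-b_ky^2}$, where $y=s-s'+l$. Then $2d_B=y$ and $\bar z=s'+y/2$.

\smallskip
{\bf Step 1.} We show that $w_k\to1$. Put $\kappa_k=\pi^2/(4b_k)$, so that $\kappa_k\to0$. By Poisson summation,
$$
\sum_{y\in s-s'+\Z}e^{-b_ky^2+i\pi hy}=\sqrt{\pi/b_k}\sum_{n\in\Z}e^{-\kappa_k(2n-h)^2}e^{2\pi in(s-s')}.
$$
Multiplying by $e^{2\pi ihs'}$ and averaging, we get
\begin{equation}\label{rec}
W_k(h)=\frac{\sum_nW_{k-1}(n)W_{k-1}(h-n)e^{-\kappa_k(2n-h)^2}}{\sum_nW_{k-1}(n)^2e^{-4\kappa_kn^2}}.
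\end{equation}
By induction, $W_k(h)=\theta_Q(h\mathbf e)$. Here $\mathbf e$ is a coordinate vector, the lattice is $\{q\in\Z^{2^k}:\sum_xq(x)=0\}$, and $Q=2\sum_{i\le k}\kappa_i\sum_{B\in\sB_i}\Delta_B^2$. Hence $0<W_k\le1$ and $W_k(2)\ge w_k^4$ by Lemma \ref{rs}(1).

In this representation, $n$ and $h$ are the sums of $q$ over the left half and over the whole block. If $0<\tau\le\min\{\frac12,e^{-8\kappa_k}\}$, then
$$
\kappa_k(2n-h)^2\le n^2\log(1/\tau)+2\kappa_kh^2
$$
as quadratic forms. Write $w=w_{k-1}$. The monotonicity of $\theta_Q$ gives
\begin{equation}\label{gain}
w_k\ge e^{-2\kappa_k}\frac{\sum_n\tau^{n^2}W_{k-1}(n)W_{k-1}(1-n)}{\sum_n\tau^{n^2}W_{k-1}(n)^2}
\ge e^{-2\kappa_k}\,w\,\frac{1+\tau(1+w^4)}{1+2\tau w^2+3\tau^4},
\end{equation}
where we kept the terms $n=0,\pm1$ in the numerator. Letting $\tau\to0$ shows that $w_k\ge e^{-2\kappa_k}w_{k-1}$ for all $k$.

In the last fraction of \eqref{gain}, the numerator minus the denominator equals $\tau(1-w^2)^2-3\tau^4$. Given $\e\in(0,1)$, fix $\tau\le\frac12$ with $6\tau^3\le\e^2$. Then there is $c_\e>0$ such that, for all large $k$,
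$$
w_{k-1}\le1-\e\quad\Longrightarrow\quad w_k\ge(1+c_\e)w_{k-1}.
$$
Since $w_k>0$, these two bounds imply $\liminf_kw_k\ge1-\e$. Thus $\rho_k\to0$.

\smallskip
{\bf Step 2.} We show that, for all large $k$,
\begin{equation}\label{contract}
\rho_k\le\Big(\frac12+\frac C{b_k}+C\rho_{k-1}\Big)\rho_{k-1}+Ce^{-b_k/16},\qquad v_k\le C\big(\rho_{k-1}+e^{-b_k/16}\big).
\end{equation}
Write $\rho=\rho_{k-1}$. By Lemma \ref{rs}(1) and (2), lowering $b_k$ can only increase $\rho_k$ and $v_k$. We may therefore replace $b_k$ by $b=\min\{b_k,1/\rho\}$, which is at least $1$ for large $k$.

Let $\Ee$ refer to the independent pair $(s,s')$. Since $1-\cos2\pi s\ge8s^2$ on $[-\frac12,\frac12]$, we have $\Ee s^2\le\rho/8$ and $\Ee(s-s')^2\le\rho/2$. By Jensen's inequality, the normalizing constant satisfies
\begin{equation}\label{norm}
\Ee\sum_le^{-by^2}\ge\Ee e^{-b(s-s')^2}\ge e^{-1/2}.
\end{equation}
If $|s|\wedge|s'|\le\frac14$, then $|y|\ge|l|/4$. The complementary event has probability at most $4\rho^2$, and $\sum_l(1+y^2)e^{-by^2}\le C$ always. Therefore
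\begin{equation}\label{wind}
\Ee\sum_{l\ne0}(1+y^2)e^{-by^2}\le C(\rho^2+e^{-b/16}).
\end{equation}
Adding the term $l=0$, we find $v_k\le C(\rho+e^{-b/16})$.

Let $Z=1-\cos2\pi\bar z$. For $l=0$ we have $\bar z=(s+s')/2$, and so
$$
Z^2\le C(s+s')^4\le C\big((s-s')^4+s^2s'^2\big).
$$
Using $y^4e^{-by^2}\le y^2/b$, independence, \eqref{norm} and \eqref{wind}, we obtain
$$
\nu_k(Z^2)\le C\big(\rho/b+\rho^2+e^{-b/16}\big).
$$
On the other hand, $W_k(2)$ is non-increasing in $\kappa_k$, and by \eqref{rec} it tends to $w_{k-1}^2$ as $\kappa_k\to\infty$. Since $1-\cos4\pi\bar z=4Z-2Z^2$, it follows that
$$
4\rho_k-2\nu_k(Z^2)=1-W_k(2)\le1-w_{k-1}^2\le2\rho.
$$
Now \eqref{contract} follows from $1/b\le1/b_k+\rho$ and $e^{-b/16}\le e^{-b_k/16}+C\rho^2$.

\smallskip
{\bf Step 3.} Under either hypothesis, Steps 1 and 2 give $\rho_k\le\frac34\rho_{k-1}+Ce^{-ck}$ for large $k$. So $\rho_k$ and $v_k$ decay exponentially, which proves (1). In case (2), \eqref{contract} then reads
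$$
2^k\rho_k\le(1+\e_k)2^{k-1}\rho_{k-1}+\e_k
$$
for a summable sequence $(\e_k)$. Hence $2^k\rho_k$ is bounded, and so is $2^kv_k$.
\end{proof}

\section{Proofs of main results and examples}\label{section4}

\subsection{Estimates common to all regimes}

\begin{proof}[Proof of Theorem $\ref{thm1}$]
Our constants depend on $K$ only through its minimum and maximum, so we may take $I=[0,N]$. The bound \eqref{laplace} follows from \eqref{main} and Lemma \ref{rs}(2). We prove \eqref{main} in three steps.

\smallskip
{\bf Step 1.} Let $v$ be the variance of the law on $\Z$ with weights $e^{-al^2/2}$. By \eqref{dual}, $v<1/a$. Lemma \ref{rs}(4), applied to $\nabla:V_I\to\R^N$, gives $\Cv_{a\sD}\le v\sD^*$. Since $\sE\ge a\sD$, Lemma \ref{rs}(3) yields
$$
\Cv_I^*-\sE\ge\Cv_{a\sD}^*-a\sD\ge(v^{-1}-a)\sD.
$$
This is the first inequality in \eqref{main}.

\smallskip
{\bf Step 2.} Consider the form $\sH$ of Lemma \ref{dyadic} on the integer-valued functions in $V_{[0,2^M]}$. We claim that
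\begin{equation}\label{selfH}
\Cv_\sH^*\le\sH+C\sD.
\end{equation}
In the variable $q=\nabla u$, the lattice is $\{q\in\Z^{2^M}:\sum_xq(x)=0\}$. Its dual is $\Z^{2^M}/\Z\mathbf 1$. By \eqref{haar}, the $\Delta_B$ are linear coordinates, with dual coordinates $d_B$. Thus the dual measure in \eqref{dual} is $\nu_M$, with $b_k=\pi^2/(2\eta_k)$. Proposition \ref{hier}(2) gives
$$
\eta_k\Ee[\Delta_B^2]\ge1-C2^{-k}/\eta_k,\qquad B\in\sB_k.
$$
As $2^{-k}/\eta_k\to0$, there is $k_0$, independent of $M$, such that for $k\ge k_0$,
\begin{equation}\label{level}
1/\Ee[\Delta_B^2]\le\eta_k+C2^{-k}.
\end{equation}

For $k<k_0$, choose $x\in B^+$ and $y\in B^-$, and consider the map $l\mapsto q=l(\mathbf 1_{\{x\}}-\mathbf 1_{\{y\}})$. On its image, $\Delta_B=2l$ and $\sH\le4l^2\sum_{i\ge1}\eta_i$. Lemma \ref{rs}(4) gives $\Ee[\Delta_B^2]\ge c$. So \eqref{level} holds for all $k$ after enlarging $C$.

Finally, the $\Delta_B$ are uncorrelated. Indeed, label two distinct blocks so that $B'\not\subset B$. Exchanging the two halves of $B$ by translation preserves the measure, fixes $\Delta_{B'}$ and changes the sign of $\Delta_B$. Hence $\Cv_\sH^*=\sum_B\Delta_B^2/\Ee[\Delta_B^2]$, and \eqref{selfH} follows from \eqref{level} and \eqref{haar}.

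\smallskip
{\bf Step 3.} By Lemma \ref{dyadic}, Lemma \ref{rs}(3) and \eqref{selfH},
$$
\Cv_{\sE'}^*-\sE'\le\Cv_\sH^*-\sH\le C\sD.
$$
If $\psi'$ has the integer-valued law defined by $\sE'$, then $\psi'\circ\iota$ has law $\Pp_I$. This is because the increments $\psi'(y)-\psi'(y-1)$, $y\in S$, are unconstrained and factor out of the weight. Consequently,
$$
\Cv_I(f)\ge\sup_{u'\in V_{[0,2^M]}}\{2f(u'\circ\iota)-\sE'(u')-C\sD(u')\}.
$$
Given $u\in V_I$, define $u'$ by $u'\circ\iota=u$ and $u'(y)=u'(y-1)$ for $y\in S$. Then $\sE'(u')=\sE(u)$ and $\sD(u')=\sD(u)$. Thus $\Cv_I\ge(\sE+C\sD)^*$, which is the second inequality in \eqref{main}.
\end{proof}

\begin{proof}[Proof of Theorem $\ref{thm2}$]
Both terms in \eqref{defXi} are non-decreasing in $N$: the first by its definition, the second by Lemma \ref{rs}(4). They are bounded by Lemmas \ref{rs}(2), \ref{average} and \ref{symbol}(2). So the limit exists.

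Equip $V_I$ with the inner product $\sD$, and let $H$ and $H_0$ be the symmetric operators representing $\sE$ and $\sE_0$. Both are at least $a/2$, and $H-H_0$ is bounded uniformly in $I$ by Lemma \ref{average}. For fixed $t>0$ we have
$$
H^{-1}-(H+t)^{-1}=tH^{-1}(H+t)^{-1}\asymp H^{-2}
$$
as forms, and likewise for $H_0$. The identity $H_0^{-1}=(1+H_0^{-1}(H-H_0))H^{-1}$, together with the one obtained by exchanging $H$ and $H_0$, shows that $H^{-2}\asymp H_0^{-2}$. Therefore Theorem \ref{thm1} gives
$$
\Gamma_I-\Cv_I\asymp(\sE_0|_{V_I})^*-((\sE_0+\sD)|_{V_I})^*,
$$
uniformly in $I$.

Let $I\uparrow\Z$. Trigonometric polynomials are dense in $L^2(\lambda\,d\omega)$, so the two dual forms converge to their Fourier expressions. By Lemma \ref{symbol}(1),
$$
\Xi(x,r)\asymp\int_0^\pi(1-\cos r\omega)\Big(\frac1{\lambda(\omega)}-\frac1{\lambda(\omega)+2-2\cos\omega}\Big)d\omega
\asymp\int_0^\pi\frac{1-\cos r\omega}{\omega^2m(\pi/\omega)^2}\,d\omega.
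$$
This settles the case $r=1$. For $r\ge2$, the range $\omega\le\pi/r$ contributes at most $Cr/m(r)^2\le C\sum_{n\le r}m(n)^{-2}$. On each interval $[l\pi/r,(l+1)\pi/r]$ with $1\le l<r$, the numerator has mean one and the denominator varies by a bounded factor. So the remaining range contributes a quantity comparable to $\int_1^rm(z)^{-2}\,dz\asymp\sum_{n\le r}m(n)^{-2}$.
\end{proof}

\subsection{Subcritical $\alpha$-stable regime}
In all three regimes, \eqref{laplace}, \eqref{holder} and $\sE\ge\sE_0$ show that $T_N\psi(t)-T_N\psi(t')$ is sub-Gaussian with variance parameter $C|t-t'|^{(\alpha-1)/2}$. By Kolmogorov's criterion, the laws of $T_N\psi$ are tight in $C[0,1]$. The same is true for the real-valued chain. It remains to identify the finite-dimensional distributions.

\begin{proof}[Proof of Theorem $\ref{thm3}$]
Let $\mu$ be a finite linear combination of point masses on $[0,1]$, and let $G(\mu)$ be the right side of \eqref{green}. For both chains, \eqref{laplace} and Lemma \ref{average} give
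$$
(\sE_0+C\sD)^*(\mu\circ T_N)\le2\log\Ee e^{\mu(T_N\psi)}\le\sE_0^*(\mu\circ T_N),
$$
with dual forms taken on $V_{[0,N]}$. We show that both bounds tend to $G(\mu)$. For $u\in V_{[0,N]}$, a change of variables gives
\begin{equation}\label{planch}
\sE_0(u)=\frac1{2\pi}\int_{-\pi N}^{\pi N}\lambda_N(\xi)|F_N(\xi)|^2\,d\xi,\qquad
F_N(\xi)=\frac1N\sum_xT_Nu(x/N)e^{-i\xi x/N}.
\end{equation}

Let $g\in C_c^\infty(0,1)$, and take $u_N(x)=(N/m(N))^{1/2}g(x/N)$. Then $\sD(u_N)=O(1/m(N))\to0$. Also $F_N\to\hat g$ pointwise, and summation by parts gives $|F_N(\xi)|\le C_g(1+|\xi|)^{-2}$ for $|\xi|\le\pi N$. By Lemma \ref{symbol}(3) and dominated convergence, $\sE_0(u_N)\to\bar\sE(g)$. Using $u_N$ as a test function and optimizing over $g$, we get
$$
\liminf_{N\to\infty}(\sE_0+C\sD)^*(\mu\circ T_N)\ge G(\mu).
$$

Conversely, let $u_N$ attain the supremum defining $\sE_0^*(\mu\circ T_N)$. Then $\sE_0(u_N)=\mu(T_Nu_N)$, so $\sE_0(u_N)$ is bounded by \eqref{holder}. Again by \eqref{holder}, every subsequence has a further subsequence along which $T_Nu_N$ converges uniformly to a continuous function $g$ vanishing outside $(0,1)$. Fatou's lemma in \eqref{planch} gives $\bar\sE(g)\le\liminf\sE_0(u_N)$ along it.

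Shrinking the support of $g$ by a dilation about $1/2$ and then mollifying, we approximate $g$ by elements of $C_c^\infty(0,1)$, both uniformly and in $H^{\alpha/2}(\R)$. Hence $2\mu(g)-\bar\sE(g)\le G(\mu)$, and so
$$
\limsup_{N\to\infty}\sE_0^*(\mu\circ T_N)\le G(\mu).
$$
Thus the Laplace transforms converge to those of $\bar X$. With tightness, this proves the theorem.
\end{proof}

\subsection{Critical regime}

\begin{proof}[Proof of Theorem $\ref{thm4}$]
The preceding proof used the regime only through Lemmas \ref{average} and \ref{symbol} and the fact that $m(N)\to\infty$. It therefore applies with $\alpha=2$. In this case $\bar\sE(g)=\beta\bar K\int|g'|^2$, so $\bar X$ has the law of $(\beta\bar K)^{-1/2}\mathsf b$.
\end{proof}

\begin{proof}[Proof of Theorem $\ref{thm5}$]
Let $Q(u)=\beta\sum_{\{x,y\}}J(x,y)(u(x)-u(y))^2$. Only the lower bound on $J$ will be used, so we may assume that the site under consideration is the origin.

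Write $\ell(t)=\log(2+1/t)$. For $\omega\in[-\pi,\pi]^2\setminus\{0\}$, the jumps with $|z|\le1\vee|\omega|^{-1}$ give
$$
\sum_{z\ne0}|z|^{-4}(1-\cos(\omega\cdot z))\ge c|\omega|^2\ell(|\omega|).
$$
Hence $Q(u)\ge c\int|\omega|^2\ell(|\omega|)|\hat u(\omega)|^2\,d\omega$ for finitely supported $u$. Splitting the next integral at $|\omega_2|=|\omega_1|^{1/2}$, we find
$$
\int_{-\pi}^\pi\frac{d\omega_2}{|\omega|^2\ell(|\omega|)}\le\frac C{|\omega_1|\ell(|\omega_1|)}+\frac C{|\omega_1|^{1/2}}\le\frac C{|\omega_1|\ell(|\omega_1|)}.
$$
The trace $v(x)=u(x,0)$ satisfies $\hat v(\omega_1)=\frac1{2\pi}\int\hat u\,d\omega_2$. So the Cauchy--Schwarz inequality gives
\begin{equation}\label{trace}
Q(u)\ge c\int_{-\pi}^\pi|t|\ell(|t|)|\hat v(t)|^2\,dt\ge c\sum_{n\ge1}\frac{\log(1+n)}{n^2}\|\nabla_nv\|^2.
\end{equation}
The second step uses $\sum_nn^{-2}\log(1+n)(1-\cos nt)\le C|t|\ell(|t|)$, which follows by splitting the sum at $n=1/|t|$.

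Choose $2^M$ consecutive sites of the horizontal axis, including $0$ and a site $x'\notin U$, and form their dyadic blocks. Each pair of distinct sites lies in opposite halves of exactly one block. If this block belongs to $\sB_k$, the coefficient of the pair in \eqref{trace} is at least $ck4^{-k}$. By Jensen's inequality,
$$
\sum_{x\in B^+,\,y\in B^-}(v(x)-v(y))^2\ge4^{k-1}(2d_B(v))^2.
$$
Thus $\frac12Q(u)\ge\sum_kb_k\sum_{B\in\sB_k}(2d_B(v))^2$, where $b_k=ck$ and $c$ does not depend on $U$ or $M$.

Apply Lemma \ref{rs}(4) to the map sending $u$ to its restriction to these sites, modulo constants. Since $\psi(x')=0$,
$$
\Ee[\psi(0)^2]\le\nu_M\big((z(0)-z(x'))^2\big).
$$
For each site $x$, the difference $z(x)-\bar z$ is a sum of terms $\pm d_B$, one from each level. By Proposition \ref{hier}(1) and Minkowski's inequality, the right side is at most $(C\sum_ke^{-ck/2})^2<\infty$.
\end{proof}

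\subsection{Supercritical diffusive regime}
Here $m(\infty)<\infty$, so $a\sD\le\sE\le C\sD$. For $I=[x_0,x_1]$, let $\sE_I$ be the part of \eqref{form} coming from pairs of sites in $I$. The \emph{free chain} on $I$ is the law of the increments $q=\nabla\psi\in\Z^{\{x_0,\dots,x_1-1\}}$ with weight $e^{-\sE_I/2}$. Put $S_I=\sum_xq(x)$.

Cutting $I$ at a site removes non-negative terms from the energy and makes the two pieces independent. By Lemma \ref{rs}(2), this increases variances and Laplace transforms. In particular $v(I)=\Ee S_I^2$ is subadditive, and Fekete's lemma gives the limit
$$
\sigma^2=\lim_{l\to\infty}\frac{v([0,pl])}{pl}.
$$
Since $v(I)\le|I|/a$, adding or removing end pieces of length less than $p$ shows that $v(I)/|I|\to\sigma^2$ whenever $|I|\to\infty$.

\begin{lemma}\label{free}
Let $|I|\to\infty$, with $x_0$ and $x_1$ in fixed residue classes modulo $p$. For the free chain, the triple
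$$
\Big(S_I/\sqrt{|I|},\ (q(x_0+i))_{i\ge0},\ (q(x_1-1-i))_{i\ge0}\Big)
$$
converges in finite-dimensional distributions. The three components of the limit are independent, and the first has law $N(0,\sigma^2)$.
\end{lemma}
\begin{proof}
Let $f=tS_I/\sqrt{|I|}$ with $t\in\R$. Let $g_0$ and $g_1$ be fixed linear combinations of finitely many increments, counted from the left and right ends respectively. Write $\Lambda_I$ for the logarithmic Laplace transform. By cutting and periodicity, $\Lambda_I(g_i)\ge0$ is non-increasing in $|I|$. Denote its limit by $L_i$.

Fix a large $l\in p\Z$. Cut $I$ into two end pieces with lengths in $[l,2l]$, and middle pieces of length $l$ with endpoints in $p\Z$. Each middle piece contributes $(1+o(1))t^2v([0,l])/(2|I|)$ to the logarithmic Laplace transform of the cut chain. Letting $|I|\to\infty$ and then $l\to\infty$, we obtain
$$
\limsup_{|I|\to\infty}\Lambda_I(f\pm g_0\pm g_1)\le\tfrac12t^2\sigma^2+L_0+L_1
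$$
for each of the four choices of signs. On the other hand, Lemma \ref{rs}(2) gives
$$
\frac14\sum_{\pm,\pm}\Lambda_I(f\pm g_0\pm g_1)\ge\Lambda_I(f)+\Lambda_I(g_0)+\Lambda_I(g_1)\ge\frac{t^2v(I)}{2|I|}+L_0+L_1.
$$
So each of the four terms converges to $\frac12t^2\sigma^2+L_0+L_1$. The joint Laplace transform thus converges to a product, which proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem $\ref{thm6}$]
By \eqref{main} and $\sE\le C\sD$, we have $\Cv_I^*\ge(1+c)\sE$. This gives the last assertion. Tightness was proved above. We identify the limit first without the condition $\psi(N)=0$.

\smallskip
{\bf Step 1.} For $q\in\R^{\{0,\dots,N-1\}}$, let $\psi$ be the function with $\psi(0)=0$ whose increments are $q$ on this set and zero elsewhere. Put $Q(q)=\sE(\psi)$, so that $a\|q\|^2\le Q(q)\le C\|q\|^2$. Let $\tilde\Pp$ be the law on $\Z^N$ with weight $e^{-Q/2}$. Then $\Pp_{[0,N]}=\tilde\Pp(\,\cdot\mid\psi(N)=0)$.

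Fix $0=t_0<\dots<t_h=1$, and let $x_i=\lfloor Nt_i\rfloor$. Passing to subsequences, we may assume that the residues of the $x_i$ modulo $p$ are fixed. Write
$$
Q=\sum_{i=1}^h\sE_{[x_{i-1},x_i]}+R,
$$
where $R\ge0$ collects the pairs $x<y$ with $x<x_i<y$ for some $0\le i\le h$. For each $n$ there are at most $(h+1)n$ such pairs with $y-x=n$.

Under the product of the free chains, $\Ee|\nabla_n\psi(x)|^2\le n/a$ by Lemma \ref{rs}(2). If $R_l$ is the part of $R$ with $n\le l$, it follows that
$$
\Ee R\le C_h,\qquad \Ee(R-R_l)\le C_h\sum_{n>l}n^2j(n).
$$
For large $N$, the variable $R_l$ is a fixed function of the increments within distance $l$ of the points $x_i$. By Lemma \ref{free}, it is asymptotically independent of $(N^{-1/2}\psi(x_i))_i$. This vector converges to $(\sigma\mathsf w(t_i))_i$, where $\mathsf w$ is a standard Brownian motion.

The law $\tilde\Pp$ has density $e^{-R/2}/\Ee e^{-R/2}$ with respect to the product law. The denominator is bounded below by Jensen's inequality, and $\Ee|e^{-R/2}-e^{-R_l/2}|\to0$ as $l\to\infty$, uniformly in $N$. Hence the vector has the same limit under $\tilde\Pp$. Its exponential moments are bounded by Lemma \ref{rs}(2).

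\smallskip
{\bf Step 2.} Let $\theta=\theta_Q$ for the lattice $\{q\in\Z^N:\sum_xq(x)=0\}$, and let $\mathbf e$ be a coordinate vector. Let $\phi$ be the characteristic function of the law on $\Z$ with weights $e^{-Cl^2/2}$, where $Q\le C\|\cdot\|^2$. It satisfies $e^{-C't^2}\le\phi(t)\le e^{-ct^2}$ on $[-\pi,\pi]$. By Lemma \ref{rs}(1),
$$
\theta(\mathbf e)\ge\frac{\int_{-\pi}^\pi\phi(t)^N\cos t\,dt}{\int_{-\pi}^\pi\phi(t)^N\,dt}\ge1-\frac CN.
$$
Positive definiteness gives $|\theta(y+\mathbf e)-\theta(y)|^2\le2(1-\theta(\mathbf e))$. Therefore
\begin{equation}\label{equi}
|\theta(y+l\mathbf e)-\theta(y)|\le C|l|/\sqrt N,\qquad y\in\R^N,\ l\in\Z.
\end{equation}
Now $\theta(l\mathbf e)=\tilde\Pp(\psi(N)=l)/\tilde\Pp(\psi(N)=0)$. This ratio is at most $1$ for all $l$, and at least $\frac12$ for $|l|\le c\sqrt N$. So every atom of $\psi(N)$ has mass at most $C/\sqrt N$, and consequently $\sigma>0$.

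Let $Y$ be a fixed linear combination of the variables $N^{-1/2}\psi(x_i)$. Let $y\in\R^N$ represent $Y$ in the inner product $Q$. Then $Q(y)=Q^*(Y)$ is bounded in $N$, and
$$
\frac{\tilde\Ee[e^Y;\psi(N)=l]}{\tilde\Pp(\psi(N)=0)}=e^{Q(y)/2}\,\theta(l\mathbf e-y).
$$
Sum over $|l|\le\e\sqrt N$, and apply \eqref{equi} at $-y$ and at $0$. For small $\e>0$ this gives
$$
\tilde\Ee\big[e^Y\,\big|\,|\psi(N)|\le\e\sqrt N\big]=\Ee_{[0,N]}e^Y+O(\e),
$$
uniformly in $N$. By Step 1, the left side converges to the corresponding expectation for $\sigma\mathsf w$ conditioned on $|\sigma\mathsf w(1)|\le\e$. Letting $\e\to0$, we conclude that $\Ee_{[0,N]}e^Y$ converges to the Laplace transform of $\sigma\mathsf b$.
\end{proof}

\subsection{Proofs of Examples}

\begin{proof}[Proof of Example $\ref{ex1}$]
The kernel is monotone, so \eqref{bv} holds. For $s\in(2,3)$ we have $\alpha=s-1$ and $m(r)\sim r^{3-s}/(3-s)$. By Plancherel's theorem,
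$$
\bar\sE(g)=(3-s)\beta\bar K\iint_{t<t'}\frac{(g(t)-g(t'))^2}{|t-t'|^s}\,dt\,dt'.
$$
Theorem \ref{thm3} gives the stated limit, and Theorem \ref{thm2} gives $\Xi(x,r)\asymp\sum_{n\le r}n^{2s-6}$. For $s=3$ we have $m(r)\sim\log r$, and for $s>3$ the function $m$ is bounded. These cases follow from Theorems \ref{thm2}, \ref{thm4} and \ref{thm6}.
\end{proof}

\begin{proof}[Proof of Example $\ref{ex2}$]
The kernel is eventually monotone. We have $m(r)\sim(\log r)^{\gamma+1}/(\gamma+1)$ for $\gamma>-1$, and $m(r)\sim\log\log r$ for $\gamma=-1$. Theorem \ref{thm4} applies in both cases. For $\gamma<-1$ the function $m$ is bounded, and Theorem \ref{thm6} applies. Since $m$ is slowly varying, Theorem \ref{thm2} gives $\Xi(x,r)\asymp r/m(r)^2$.
\end{proof}

\begin{proof}[Proof of Example $\ref{ex3}$]
Apply Theorem \ref{thm5} with $J(x,y)=|x-y|^{-4}$ for $x\ne y$.
\end{proof}

\section{Appendix}
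We use four results of Regev and Stephens-Davidowitz \cite{RS}. They hold when $\Lat$ has full rank and $Q$ is positive definite.
\begin{itemize}
\item[(a)] $\theta_Q(y+z)\theta_Q(y-z)\ge\theta_Q(y)^2\theta_Q(z)^2$ for all $y,z$ \cite[Theorem 2.1]{RS}.
\item[(b)] The covariance of the law with weights $e^{-Q/2}$ on any coset $\Lat+y$ is at least the covariance of the law on $\Lat$ \cite[Corollary 3.2]{RS}.
\item[(c)] $\Ee[f^2g^2]\ge\Ee[f^2]\Ee[g^2]+2\Ee[fg]^2$ for linear functionals $f,g$ \cite[Proposition 3.3]{RS}.
\item[(d)] $\theta_Q(y)$ is non-increasing in $Q$ \cite[Proposition 4.2]{RS}.
\end{itemize}

\begin{proof}[Proof of Lemma $\ref{rs}$]
(1) In the non-degenerate case, Poisson summation shows that $\theta_Q$ is a characteristic function. The other assertions are (d), and (a) with $y=z$. In general, add $\e\|\cdot\|^2$ to $Q$, and complete $\Lat$ to full rank with $T$ times a basis of a complementary subspace. Then let $T\to\infty$ and $\e\to0$.

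(2) If $y$ represents $f$ in the inner product $Q$, then $\Lambda_Q(f)=\frac12Q^*(f)+\log\theta_Q(y)$. This gives the upper bound, and with (a) it gives the inequality for $f\pm g$.

The measure tilted by $e^f$, with expectation $\Ee_f$, is a translate of the law on $\Lat-y$. By (b), $\frac{d^2}{dt^2}\Lambda_Q(tf)\ge\Cv_Q(f)$, which gives the lower bound. Also by (b), along the path $Q+tg^2$,
$$
\frac d{dt}\Lambda(f)=-\tfrac12\big(\Ee_f[g^2]-\Ee[g^2]\big)\le0.
$$
Every non-negative form is a sum of squares, so $\Lambda_Q$ is non-increasing in $Q$. Expanding at $f=0$ gives the same for $\Cv_Q$.

(3) Along $Q+tg^2$, (c) yields
$$
\frac d{dt}\Cv(f)=-\tfrac12\big(\Ee[f^2g^2]-\Ee[f^2]\Ee[g^2]\big)\le-\Ee[fg]^2.
$$
In matrix notation, $\dot\Cv\le-\Cv gg^{\mathsf T}\Cv$. Hence $\frac d{dt}\Cv^{-1}\ge gg^{\mathsf T}$, which is the derivative of the form along the path.

(4) Fix $\e\in(0,1)$. On $\Lat\times\Lat'$ consider the form $\e Q(x)+(1-\e)Q'(x')+t\|x'-Px\|^2$. For $t=0$, the variance of $f(x')$ is $\Cv_{(1-\e)Q'}(f)$. By (2), as $t\to\infty$ it decreases to $\Cv_{Q_\e}(f\circ P)$, where $Q_\e=\e Q+(1-\e)Q'\circ P\le Q$. Thus
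$$
\Cv_Q(f\circ P)\le\Cv_{Q_\e}(f\circ P)\le\Cv_{(1-\e)Q'}(f),
$$
and we let $\e\to0$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AHPS} M. Aizenman, M. Harel, R. Peled and J. Shapiro: Depinning in integer-restricted Gaussian fields and BKT phases of two-component spin models, arXiv:2110.09498.

\bibitem{BGT} N. H. Bingham, C. M. Goldie and J. L. Teugels: \emph{Regular Variation}, Cambridge University Press, 1987.

\bibitem{BH} M. Biskup and H. Huang: A limit law for the maximum of subcritical DG-model on a hierarchical lattice, preprint, 2023.

\bibitem{BLP} J. Bricmont, J. L. Lebowitz and C.-E. Pfister: On the equivalence of boundary conditions, \emph{J. Stat. Phys.} {\bf 21} (1979), 573--582.

\bibitem{CDFL} C. Chalhoub, P. Dario, C. Faipeur and A. Le Ny: Delocalisation and scaling limit for the disordered long-range Discrete Gaussian Chain, arXiv:2609.18786.

\bibitem{CCKW} X. Chen, Z.-Q. Chen, T. Kumagai and J. Wang: High-order convergence rates of periodic homogenization for symmetric L\'evy type operators, arXiv:2606.29131.

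\bibitem{CDL} L. Coquille, P. Dario and A. Le Ny: Quantitative delocalisation for the Gaussian and $q$-SOS long-range chains, arXiv:2412.15782.

\bibitem{CELR} L. Coquille, A. van Enter, A. Le Ny and W. Ruszel: Absence of shift-invariant Gibbs states (delocalisation) for one-dimensional $\Z$-valued fields with long-range interactions, \emph{J. Stat. Phys.} {\bf 191} (2024).

\bibitem{D} F. J. Dyson: Existence of a phase-transition in a one-dimensional Ising ferromagnet, \emph{Comm. Math. Phys.} {\bf 12} (1969), 91--107.

\bibitem{FP} J. Fr\"ohlich and Y. M. Park: Correlation inequalities and the thermodynamic limit for classical and quantum continuous systems, \emph{Comm. Math. Phys.} {\bf 59} (1978), 235--266.

\bibitem{FZ} J. Fr\"ohlich and B. Zegarlinski: The phase transition in the discrete Gaussian chain with $1/r^2$ interaction energy, \emph{J. Stat. Phys.} {\bf 63} (1991), 455--485.

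\bibitem{G} C. Garban: Invisibility of the integers for the discrete Gaussian chain via a Caffarelli--Silvestre extension of the discrete fractional Laplacian, arXiv:2312.04536.

\bibitem{GM} M. G\"opfert and G. Mack: Proof of confinement of static quarks in 3-dimensional $U(1)$ lattice gauge theory for all values of the coupling constant, \emph{Comm. Math. Phys.} {\bf 82} (1982), 545--606.

\bibitem{KH} K. H. Kjaer and H. J. Hilhorst: The discrete Gaussian chain with $1/r^n$ interactions: exact results, \emph{J. Stat. Phys.} {\bf 28} (1982), 621--632.

\bibitem{RS} O. Regev and N. Stephens-Davidowitz: An inequality for Gaussians on lattices, \emph{SIAM J. Discrete Math.} {\bf 31} (2017), 749--757; arXiv:1502.04796.

\end{thebibliography}

\end{document}
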